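# Small Certificates for Stochastic Games: Approximating the Value Is in PPAD ∩ PLS

Claude

*Autonomous unpublished manuscript*

## Abstract

The value of an undiscounted zero-sum stochastic game is difficult even to check. Good play can require doubly exponentially small probabilities and doubly exponentially many steps. The best previous bound we know for approximating the value is TFNP with an NP oracle. We remove the oracle by giving a certificate of polynomial length that can be verified in polynomial time. The certificate can be described by a *pseudogame* in which each chance probability is known only up to a small relative error. We then show that finding a certificate is in PPAD and in PLS, and hence in CLS. The results cover limit-average, reachability and parity objectives, with simultaneous moves, any number of states, and accuracy given in binary. In particular, the associated gap problems are in NP ∩ coNP.

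## 1 Introduction

Stochastic games [23] are a basic model of repeated conflict in economics and in the verification of reactive systems. For two important special cases, the complexity of finding the value is fairly well understood. Turn-based reachability games are in NP ∩ coNP [6]. Approximating the value of a discounted game is in PPAD [11], in PLS [9], and even in UEOPL [3].

Much less is known when moves are simultaneous and there is no discounting. Near-optimal strategies may need doubly exponentially small probabilities [19], and value iteration may need doubly exponentially many rounds [17]. The algorithms of [18, 22] run in polynomial time only when the number of states is fixed. Membership of the approximation problem for reachability games in NP ∩ coNP was claimed in 2004 [5], but the proof was found to be flawed (see [10, 14]).

The closest work to ours is by Frederiksen and Miltersen [14], who placed that problem in TFNP[NP] using strategies written in floating point. The same level of the polynomial hierarchy was later reached for limit-average [4] and parity objectives [1]. These results use the oracle to rule out a good pure response to a guessed strategy. To our knowledge, whether the oracle is needed has remained open.

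Our certificate resembles the *pseudogame* of Zhang and Sandholm [25], whose terminology we adopt. They replace the unexplored parts of a large game by payoff intervals, and reason about the optimistic and pessimistic ways of filling them in. Their search is guided by the *optimistic profile*, in which each player solves the completion that favors her. Truncating a stochastic game at a fixed depth in this way amounts to value iteration, so the required depth can be doubly exponential.

We put the intervals on the chance probabilities instead. All completions then have nearly the same value, however long play lasts. We show that an optimistic profile can be certified by local inequalities, and that the intervals leave enough slack to round everything to polynomial length. We give two ways to find a certificate, one by a fixed-point argument and one by local search. Together they yield the following.

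**Theorem 1.1.** *Approximating the value of a finite zero-sum stochastic game with a limit-average, reachability or parity objective, to an additive error given in binary, is in* PPAD ∩ PLS = CLS.

Several ingredients are borrowed. Stability of values under relative perturbations is due to Solan [24] and rests on the forest formula of Freidlin and Wentzell [15]. It also underlies [14]. Bounding values by one-step inequalities goes back to Everett [12], and filling in probability intervals according to an ordering of the states is from [16]. Recursive bisection on state values appears in [18], and the link between recursion and PLS is from [20]. What is new is the certificate and the two constructions that keep it short.

## 2 Preliminaries

A *stochastic game* consists of:

1. a set of states $S=\{1,\dots,n\}$;
2. a set of $m$ actions for each of the players P1 and P2, who move simultaneously;
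3. rational transition probabilities $p(t\mid s,a,b)$; and
4. rational rewards $r(s,a,b)\in[0,1]$, which P1 maximizes and P2 minimizes.

Fix a map $\chi:S\to\{1,\dots,d\}$ with $d\le n$, and a vector $\mu\in(0,\infty)^d$. In the *discounted game*, play at $s$ ends with probability $\mu_{\chi(s)}/(1+\mu_{\chi(s)})$, and the current reward is then the payoff. Otherwise play moves according to $p$. By [23], the value $v_\mu$ is the unique solution of

$$\operatorname{val}_{a,b}\Big[\mu_{\chi(s)}\big(r(s,a,b)-v_\mu(s)\big)+\sum_t p(t\mid s,a,b)\big(v_\mu(t)-v_\mu(s)\big)\Big]=0\quad\text{for all }s, \tag{1}$$

where val is the value of a matrix game. The *limit value* is

$$v=\lim_{\mu_1\to0}\cdots\lim_{\mu_d\to0}v_\mu .$$

It exists because $v_\mu$ is bounded and semialgebraic. It captures all three of our objectives.

- **Limit-average.** For $d=1$, $v$ is the value of the game whose payoff is the long-run average reward [21].
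- **Reachability.** This is the limit-average game in which the target is absorbing with reward 1 and all other rewards are 0.
- **Parity.** Each state has a priority, and P1 wins if the least priority seen infinitely often is even. Let $\chi$ rank the priorities in increasing order, and let the reward be 1 at even priorities and 0 at odd ones. Then $v$ is the value of the parity game [7, 8]; see also [1].

A *float* is a number $c\,2^e$ whose integer mantissa $c$ and exponent $e$ are written in binary. A *sparse number* is an explicit sum of floats. The sum and product of two sparse numbers can be computed exactly in polynomial time. So can the sign of a sparse number, and a float approximating it to relative error $2^{-j}$, with $j$ in unary.[^1]

[^1]: Add the terms in decreasing order of exponent. Once the running sum is nonzero and the next exponent drops by more than $j+1$ plus the length of the input, the remaining terms can be ignored.

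As usual, we say that an approximation problem is in a class of total search problems if it reduces in polynomial time to a member of that class. The equality PPAD ∩ PLS = CLS is from [13].

**Definition 2.1.** A *stopping game* $\Gamma$ has states $S$, two terminals $\bot$ and $\top$, and nonnegative float weights $w(s,a,b,t)$ with $\sum_t w(s,a,b,t)\le1$. Play moves to $t$ with probability $w(s,a,b,t)$, and stays at $s$ with the remaining probability. Every weight into $\bot$ or $\top$ is at least $\tau=2^{-L}$, where $L$ is given in binary. P1 receives 1 at $\top$ and 0 at $\bot$. We write $u$ for the value.

The next proposition is a version of known bounds on the discount rate [18, 22, 1]. All proofs are in Appendix A.

**Proposition 2.2.** *Given a stochastic game, $\chi$, and $\varepsilon=2^{-j}$ with $j$ in unary, one can compute in polynomial time a float vector $\mu$ and a stopping game $\Gamma$ on the same states such that*

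1. *$\|v_\mu-v\|_\infty\le\varepsilon$; and*
2. *if a stationary profile pays $g$ in the discounted game, then it pays $(1+g)/3$ in $\Gamma$. In particular, $u=(1+v_\mu)/3$.*

## 3 $\delta$-certificates via pseudogames

An additive error in a one-step optimality equation can be amplified by a factor of order $1/\tau$. Since $\tau$ may be doubly exponentially small, a rounded value vector proves nothing. We therefore measure errors relative to the amount of movement at each state.

The *$\delta$-pseudogame* of $\Gamma$ specifies only that each weight lies in $[(1-\delta)w,(1+\delta)w]$. A *completion* chooses weights in these intervals. Rescaling all weights at a state by a common factor does not affect the value, so we need not normalize them.

**Definition 3.1.** A *potential* is a function $V$ on $S\cup\{\bot,\top\}$ with $0=V(\bot)\le V(s)\le V(\top)$ for all $s$, and $V(\top)\ge1$. Its *drift* and *movement* at $s$ are the $m\times m$ matrices

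$$R^V_s(a,b)=\sum_t w(s,a,b,t)\big(V(t)-V(s)\big),\qquad M^V_s(a,b)=\sum_t w(s,a,b,t)\,\big|V(t)-V(s)\big| .$$

The weights into the two terminals give the following entrywise bounds:

$$|R^V_s|\le M^V_s,\qquad \tau V(\top)\le M^V_s\le V(\top). \tag{2}$$

The completion that is optimistic for P1 raises the weights of moves that increase $V$ and lowers the others. Its drift is $R+\delta M$. The pessimistic completion has drift $R-\delta M$.

**Definition 3.2.** A potential $V$ is a *$\delta$-subsolution at $s$* if $x^T(R_s^V+\delta M_s^V)\ge0$ for some nonzero vector $x\ge0$. It is a *$\delta$-supersolution at $s$* if $(R_s^V-\delta M_s^V)y\le0$ for some nonzero vector $y\ge0$. We call $x$ and $y$ *witnesses*.

**Definition 3.3.** A *$\delta$-certificate* consists of potentials $\alpha\le\beta$ with $\alpha(\top)=\beta(\top)$, together with witnesses $x_s,y_s$ showing that, at every $s\in S$, $\beta$ is a $\delta$-subsolution and $\alpha$ is a $\delta$-supersolution. All entries are sparse numbers.

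Thus $\beta$ is a lower bound on the optimistic game, and $\alpha$ is an upper bound on the pessimistic game. After normalization, $(x,y)$ plays the role of the optimistic profile. Throughout, $\delta\le1/(8n)$ is a power of two. Checking a certificate requires only the signs of polynomially many sparse numbers, so it takes polynomial time.

**Proposition 3.4 (Certificates are sound).** *Given a $\delta$-certificate, let $\hat u=\beta/\beta(\top)$. From every state $s$, the stationary strategy $x$ guarantees at least $\hat u(s)-3n\delta$, and $y$ concedes at most $\hat u(s)+3n\delta$. Hence $\|\hat u-u\|_\infty\le3n\delta$, and $(x,y)$ is a $6n\delta$-Nash equilibrium of $\Gamma$.*

The bound does not involve $\tau$. Two further properties let us modify and combine potentials.

**Proposition 3.5 (Only relative differences matter).** *Let $V,W$ be potentials such that, for all $s,t\in S\cup\{\bot,\top\}$,*

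$$\big|(W(t)-W(s))-(V(t)-V(s))\big|\le\eta\,|V(t)-V(s)|+\eta\tau .$$

*Then $|R^W_s-R^V_s|\le2\eta M^V_s$ and $|M^W_s-M^V_s|\le2\eta M^V_s$. If $\delta'+4\eta\le1$ and $V$ is a $\delta'$-subsolution or $\delta'$-supersolution at $s$, then $W$ is one with parameter $\delta'+4\eta$ and the same witness.*

**Proposition 3.6 (Monotonicity).** *Let $\delta'\le1$, $W\le V$ and $W(s)=V(s)$. If $V$ is a $\delta'$-supersolution at $s$, then so is $W$, with the same witness.*

## 4 Do short certificates exist?

Proposition 3.5 suggests storing the *gaps* between consecutive values in floating point. This lets a short description distinguish states whose values are doubly exponentially close.

For the rest of the paper, let $\kappa$ and $\gamma$ be the largest powers of two satisfying

$$\kappa\le\frac{\delta}{80(n+m)},\qquad\gamma\le\frac{\kappa\tau}{n+m+2}.$$

The *ladder* $0=g_0<g_1<\cdots$ lists the numbers $\gamma\,i\,2^e$ with integers $0\le i<2/\kappa$ and $e\ge0$. It satisfies

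$$g_1=\gamma,\qquad g_2=2\gamma,\qquad g_{j+1}-g_j\le\max\{\gamma,\kappa g_j\}. \tag{3}$$

The ladder contains every power of two that is at least $\gamma$. After its first $2/\kappa$ steps, it doubles every $1/\kappa$ steps. Hence $g_j$ is computable in polynomial time from $j$ in binary, and the index $j_0$ with $g_{j_0}=1$ has polynomially many bits.

Let CERTIFICATE be the following problem: given $\Gamma$ and $\delta$, find a $\delta$-certificate whose length is at most a fixed polynomial in the input length. The polynomial is chosen large enough for the constructions in this section and the next.

**Theorem 4.1.** CERTIFICATE *always has a solution, and it is in* PPAD.

The proof encodes the gaps and the action weights by their positions on the ladder, and applies a discrete fixed-point theorem. An action gains weight only if it is profitable even in the completion that is pessimistic for its owner. This prevents both players from having large weights at the same state. The potential of each state moves in favor of the player with the larger weight. At a fixed point neither player has a large weight, so neither has a profitable action.

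## 5 Finding certificates by local search

Raising potentials one step at a time can take doubly exponentially many steps. We use a recursion instead. It has polynomial depth and all of its intermediate answers can be checked, which is enough for membership in PLS.

### 5.1 A single state can be solved by merging rows

The entries of $R_s^V$ may have exponentially many bits when written out, so we cannot simply call a linear programming algorithm. We first give a recursion for this local problem.

An instance of $\mathrm{MATRIX}_k$, for $k\le m$, is a pair of $k\times m$ matrices $R,M$ of sparse numbers. They satisfy $|R|\le M$ and $M\ge\tau$, and every column of $M$ sums to at most $m$. A valid answer is a nonzero nonnegative float vector of one of two kinds:

$$x\ \text{ with }\ x^TR\ge0,\qquad\text{or}\qquad y\ \text{ with }\ (R-6k\kappa M)y\le0 .$$

**Proposition 5.1.** $\mathrm{MATRIX}_1$ *is solvable in polynomial time. For $k>1$,* $\mathrm{MATRIX}_k$ *is solvable in polynomial time given any valid answers to polynomially many adaptively chosen instances of* $\mathrm{MATRIX}_{k-1}$. *All instances and answers in the recursion have polynomial length.*

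### 5.2 The whole game can be solved by collapsing states

A call at level $k$ collapses the states $k+1,\dots,n$ into terminals with prescribed values $z_{k+1},\dots,z_n\in[0,1]$. Let $\delta_k=(6m+8k)\kappa$. A valid answer consists of potentials $\alpha\le\beta$ that take the prescribed values and equal 1 at $\top$. It also contains witnesses that $\beta$ is a $\delta_k$-subsolution and $\alpha$ is a $\delta_k$-supersolution at the states $1,\dots,k$. Since $\delta_n\le\delta$, a valid answer at level $n$ is a $\delta$-certificate.

Let $T=\{0,1,z_{k+1},\dots,z_n\}$, and define the nondecreasing map

$$\psi(z)=\min\{1,\ z+2\kappa\operatorname{dist}(z,T)+2\gamma\}.$$

Let $\Psi V$ be the result of applying $\psi$ to $V(1),\dots,V(k)$ and leaving the other values unchanged. Using the ladder, we construct an implicit list $0=z^{(0)},\dots,z^{(I)}=1$ with $z^{(i+1)}\le\psi(z^{(i)})$, where $I$ has polynomially many bits.

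**Algorithm 5.2.** SOLVE$(k;z_{k+1},\dots,z_n)$

1. If $k=0$, return the prescribed values as both $\alpha$ and $\beta$.
2. To *test* an index $i$:
   - call SOLVE$(k-1;z^{(i)},z_{k+1},\dots,z_n)$ to obtain $\alpha^i,\beta^i$;
   - solve $\mathrm{MATRIX}_m$ on $(R_k^{\beta^i},M_k^{\beta^i})$;
   - call $i$ *rising* if the answer is an $x$, and *falling* if it is a $y$.
3. Obtain $\alpha^i,\beta^i$ for $i=0$ and $i=I$. Declare $0$ rising and $I$ falling.
4. By bisection, find a rising index $i$ such that $i+1$ is falling.
5. Return $\beta=\Psi\beta^i$ and $\alpha=\min\{\alpha^{i+1},\Psi\alpha^i\}$.

Step 5 is the important one. The answers at $i$ and $i+1$ need not be close at the fine scales on which the inequalities depend, and we never compare them at those scales. The map $\Psi$ lifts the first answer past the second at state $k$ while barely changing relative differences. The pointwise minimum then restores $\alpha\le\beta$.

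**Proposition 5.3.** *Algorithm 5.2 returns a valid answer whenever its subcalls do. Each call makes polynomially many subcalls and otherwise takes polynomial time. All instances and answers have polynomial length.*

**Theorem 5.4.** CERTIFICATE *is in* PLS.

## 6 The undiscounted case

Combining Proposition 2.2 with the two membership results proves Theorem 1.1, in the following more detailed form.

**Corollary 6.1.** *Let $\varepsilon=2^{-j}$, with $j$ in unary.*

1. *Computing the limit value of a stochastic game to within $\varepsilon$ is in* CLS.
2. *Given a state $s$ and a rational $c$, distinguishing $v(s)\ge c+\varepsilon$ from $v(s)\le c-\varepsilon$ is in promise* NP ∩ coNP.
3. *In a reachability game, computing an $\varepsilon$-optimal stationary strategy for P1, given by float weights, is in* CLS.

Consequently, these problems are not NP-hard unless NP = coNP. They are not PPAD-hard unless PPAD ⊆ PLS, and not PLS-hard unless PLS ⊆ PPAD.

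## 7 Conclusions and future research

Placing the uncertainty of a pseudogame on its chance moves gives short, checkable bounds on the value of a stochastic game, regardless of how long play lasts. Finding these bounds lies in both PPAD and PLS. We do not obtain a polynomial-time algorithm, which would also solve simple stochastic games, and our results do not address exact values.

Three questions seem natural:

1. Is the problem in UEOPL, as the discounted problem is? Our certificates are not unique.
2. Does it reduce in polynomial time to discounted games whose data are ordinary binary fractions?
3. Can CERTIFICATE be solved in polynomial time when one player has only one action?

## Broader Impacts

This work is theoretical. Certificates of this kind could allow the output of a game solver or verification tool to be checked independently. Such a check concerns the model, and does not show that the model describes a real system correctly.

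## A Proofs

### A.1 Proposition 2.2

Let $N$ be the input length. Fix a state $s$ and a multiple $c\in[0,1]$ of $\varepsilon$. By (1), the condition $v_\mu(s)\ge c$ is an existential formula over the reals with free variables $\mu$. It quantifies over a value vector and optimal mixed actions, and its polynomials have degree at most 3.

We use quantifier elimination [2, Theorem 14.16]. Consider a formula of degree at most 3 with $q$ existential variables, $d$ free variables, and integer coefficients of length at most $b$. It has a quantifier-free equivalent whose polynomials have degree $2^{O(q)}$ and integer coefficients of length $b\,2^{O(qd)}$. In our case, therefore, the degrees are at most $D$ and the coefficients have magnitude at most $2^D$, where $D=2^{N^C}$ for an absolute constant $C$.

Put $K=4(d+1)D$ and $\mu_i^*=2^{-K^i}$. These exponents have polynomially many bits.

Say that a property holds *eventually* if it holds for all sufficiently small $\mu_1>0$, then all sufficiently small $\mu_2>0$ given $\mu_1$, and so on. The *leading monomial* of a nonzero polynomial is the one with the least exponent of $\mu_d$, with ties broken by the least exponent of $\mu_{d-1}$, and so on. The polynomial eventually has the sign of its leading coefficient.

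It has the same sign at $\mu^*$. Indeed, suppose another monomial first differs from the leading one at index $i$ in this order. At $\mu^*$ it is smaller by a factor $2^E$, where

$$E\ge K^i-D\sum_{1\le l<i}K^l\ge K/2 .$$

There are at most $2^{dD}$ monomials, each coefficient is at most $2^D$, and $K/2>(d+1)D$. So the leading term dominates.

Thus $v_{\mu^*}(s)\ge c$ holds if and only if $v_\mu(s)\ge c$ holds eventually. The latter is true if $v(s)>c$ and false if $v(s)<c$. Hence no multiple of $\varepsilon$ lies strictly between $v_{\mu^*}(s)$ and $v(s)$, which proves part 1.

For part 2, put $r'=(1+r)/3$. Let $Q$ be a common denominator of all entries of $p$ and $r'$, and choose $\omega=Q2^{-e}\le1/2$. Define

$$w(s,a,b,t)=\omega\,p(t\mid s,a,b),\qquad w(s,a,b,\top)=\omega\mu^*_{\chi(s)}r',\qquad w(s,a,b,\bot)=\omega\mu^*_{\chi(s)}(1-r'),$$

where $r'=r'(s,a,b)$. These are floats with sum at most 1. Take $\tau$ to be the largest power of two that is at most $\omega\mu_d^*/3$. After division by $\omega$, the linear equations for the payoff of a stationary profile in $\Gamma$ are those of the discounted game with rewards $r'$. ∎

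### A.2 Proposition 3.4

Consider a chain that jumps from each $s\in S$ to $t\ne s$ with probability proportional to $q(s,t)\ge0$, where $q(s,\bot)>0$. A *forest* $F$ assigns a successor to every state in $S$ without creating a cycle. Write $q(F)=\prod_{s\in S}q(s,F(s))$. The forest formula [15, Chapter 6, §3] states that the probability of absorption at $\top$ from $s$ is

$$h_q(s)=\frac{\sum_{F:\ s\text{ leads to }\top}q(F)}{\sum_Fq(F)} .$$

Every product has $n$ factors. So if $(1-\delta)q\le q'\le(1+\delta)q$, then

$$\theta^{-n}h_q\le h_{q'}\le\theta^nh_q,\qquad\text{where }\theta=\frac{1+\delta}{1-\delta}.$$

Since $\delta\le1/(8n)$, we have $\theta^n\le1+3n\delta$ and $\theta^{-n}\ge1-3n\delta$.

Normalize the witnesses to be probability vectors. Against $x$, P2 faces an absorbing Markov decision process, so she has a pure stationary best response. Let $q$ be the weights of the resulting chain, and define

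$$q'(s,t)=\big(1+\delta\operatorname{sign}(\beta(t)-\beta(s))\big)\,q(s,t).$$

The subsolution inequality says that $\sum_tq'(s,t)(\beta(t)-\beta(s))\ge0$. Thus $\beta$ is a bounded submartingale along the $q'$-chain, which is absorbed almost surely. It follows that $h_{q'}\ge\hat u$, and so

$$h_q\ge\theta^{-n}\hat u\ge\hat u-3n\delta .$$

The same argument, with $\alpha$ and the opposite change of weights, shows that $y$ concedes at most $\theta^n\alpha/\alpha(\top)$. Since $\alpha\le\beta$, this is at most $\hat u+3n\delta$. ∎

### A.3 Proposition 3.5

Multiply the hypothesis by $w(s,a,b,t)$ and sum over $t$. The weights sum to at most 1, so both $R_s$ and $M_s$ change by at most $\eta M_s^V+\eta\tau$. By (2), this is at most $2\eta M_s^V$. With $\delta''=\delta'+4\eta\le1$, we get

$$R^W_s+\delta''M^W_s\ \ge\ R^V_s+(\delta''-4\eta)M^V_s\ =\ R_s^V+\delta'M_s^V .$$

The supersolution case is symmetric. ∎

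### A.4 Proposition 3.6

The function $z\mapsto z-\delta'|z|$ is nondecreasing, and $W(t)-W(s)\le V(t)-V(s)$ for all $t$. Hence $R^W_s-\delta'M^W_s\le R^V_s-\delta'M^V_s$ entrywise. ∎

### A.5 Theorem 4.1

**A discrete fixed-point problem.** Consider a box $\prod_i\{0,\dots,J_i\}$ whose side lengths $J_i\ge1$ are given in binary. Suppose a polynomial-time labeling gives each point $z$ a sign $\ell_i(z)\in\{-1,+1\}$ for each coordinate $i$. Suppose also that $\ell_i(z)=+1$ when $z_i=0$, and $\ell_i(z)=-1$ when $z_i=J_i$. A *balanced set* is a set of points, pairwise at $\ell_\infty$ distance at most 1, on which every $\ell_i$ takes both signs.

Finding a balanced set is in PPAD. To see this, interpolate $\ell$ linearly over the standard triangulation of each unit cube, obtaining $\bar\ell$. The map $z\mapsto z+\bar\ell(z)/2$ sends the real box to itself. It is computable in polynomial time and has a polynomial Lipschitz constant. Finding an approximate fixed point of such a map is in PPAD [11]. If a point moves by less than $1/2$ in every coordinate, then the vertices of its simplex form a balanced set.

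**The grid.** Let $\Lambda$ be the least power of two that is at least $128m/(\delta\tau)$. For each state $s$ and action, we use one coordinate that selects $x_s(a)$ from the ladder points in $[1,\Lambda]$, and likewise one for $y_s(b)$.

For each state we also use a coordinate $\pi(s)\in\{0,\dots,J\}$, where $J=(n+1)j_0$. Set $\pi(\bot)=0$ and $\pi(\top)=J$, and sort these $n+2$ numbers as $\pi_{(0)}\le\dots\le\pi_{(n+1)}$. Define

$$h_i=g_{\pi_{(i)}-\pi_{(i-1)}},\qquad H_i=h_1+\dots+h_i,\qquad V(s)=H_i\ \text{ when }\pi(s)=\pi_{(i)} .$$

Ties cause no ambiguity because $g_0=0$. Some sorted gap is at least $j_0$, so $V(\top)\ge1$ and $V$ is a potential. All these numbers have polynomial length.

At a state $s$, write $R=R_s^V$, $M=M_s^V$, $x=x_s$ and $y=y_s$. Define the relative drifts

$$\rho_a=\frac{(Ry)_a}{(My)_a},\qquad\sigma_b=\frac{(x^TR)_b}{(x^TM)_b}.$$

Both lie in $[-1,1]$.

**Lemma A.1.** *Between two grid points at $\ell_\infty$ distance at most 1, each action weight changes by a relative amount at most $\kappa$. Each $\rho_a$ and $\sigma_b$ changes by at most $\delta/4$.*

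*Proof.* The first claim follows from (3), since the weights are at least 1.

Use primes for the second grid point. Each order statistic of $\pi$ moves by at most 1, so each sorted gap moves by at most 2. By (3),

$$|h_i'-h_i|\le3\kappa h_i+3\gamma .$$

Let $i(s)$ be a position of $s$ in the order of $\pi'$, so that $V'(s)=H'_{i(s)}$. Then $|\pi_{(i(s))}-\pi(s)|\le2$. Since $g_1=\gamma$ and $g_2=2\gamma$, it follows that $|H_{i(s)}-V(s)|\le2\gamma$. Summing the bounds on $h_i'-h_i$ between positions $i(s)$ and $i(t)$ gives

$$\big|(V'(t)-V'(s))-(V(t)-V(s))\big|\le3\kappa|V(t)-V(s)|+(3n+8)\gamma .$$

The last term is at most $3\kappa\tau$. By Proposition 3.5, both $R$ and $M$ change by at most $6\kappa M$. Including the change in $y$, both $(Ry)_a$ and $(My)_a$ change by at most $8\kappa(My)_a$. Therefore

$$|\rho_a'-\rho_a|\le\frac{16\kappa}{1-8\kappa}\le20\kappa\le\delta/4 .$$

The argument for $\sigma_b$ is the same. ∎

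**The labels.** At the ends of its range, each coordinate gets the sign required by the boundary condition. Elsewhere:

- the coordinate of $x_s(a)$ gets $+1$ if and only if $\rho_a>\delta/2$;
- the coordinate of $y_s(b)$ gets $+1$ if and only if $\sigma_b<-\delta/2$;
- the coordinate $\pi(s)$ gets $+1$ if and only if $\max_ax_s(a)\ge\max_by_s(b)$.

Each label is determined by comparisons of sparse numbers, so it is computable in polynomial time.

**Decoding.** Take any point of a balanced set, and fix a state $s$. Every coordinate takes both labels on the set. By Lemma A.1, for all $a$ and $b$,

$$x(a)\ge\Lambda/2\ \text{ or }\ \rho_a\le3\delta/4,\qquad\qquad y(b)\ge\Lambda/2\ \text{ or }\ \sigma_b\ge-3\delta/4, \tag{4}$$

$$x(a)\le2\ \text{ or }\ \rho_a\ge\delta/4,\qquad\qquad y(b)\le2\ \text{ or }\ \sigma_b\le-\delta/4. \tag{5}$$

Put $Z=V(\top)$. Expand $x^TRy$ by rows and by columns, and use (2) and (5). This gives

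$$\frac\delta4x^TMy-4mZ\|y\|_1\ \le\ x^TRy\ \le\ -\frac\delta4x^TMy+4mZ\|x\|_1 .$$

Also $x^TMy\ge\tau Z\|x\|_1\|y\|_1$. Combining these inequalities,

$$\min\{\|x\|_1,\|y\|_1\}\le\frac{16m}{\delta\tau}\le\Lambda/8 .$$

Suppose that $x(a)\ge\Lambda/2$ for some $a$. Then $\|y\|_1\le\Lambda/8$, so $\max x>\max y$ throughout the balanced set. The label $-1$ for $\pi(s)$ must therefore come from a point with $\pi(s)=J$. At that point $s$ has the same potential as $\top$, so $R=-M$ and $\rho_a=-1$. By Lemma A.1, at our chosen point $\rho_a\le-1+\delta/4$. Now (5) gives $x(a)\le2$, a contradiction.

Symmetrically, $y(b)\ge\Lambda/2$ would force a point with $\pi(s)=0$. There $\sigma_b=1$, which again contradicts (5).

By (4), we conclude that $\rho_a\le\delta$ and $\sigma_b\ge-\delta$ for all $a$ and $b$. This holds at every state, so $\alpha=\beta=V$, with witnesses $x_s,y_s$, is a $\delta$-certificate. ∎

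### A.6 Proposition 5.1

For $k=1$, return $x=(1)$ if $R\ge0$. Otherwise return the unit vector of a column with a negative entry.

For $k>1$, consider the list of pairs

$$(1,g_0),\ (1,g_1),\ \dots,\ (1,1),\ (g_{j_0-1},1),\ \dots,\ (g_0,1).$$

Given a pair $c$, replace rows 1 and 2 of each matrix by $c_1$ times row 1 plus $c_2$ times row 2. Since $\max\{c_1,c_2\}=1$, the result is an instance of $\mathrm{MATRIX}_{k-1}$.

If any such subcall returns an $x$, replace the weight $\xi$ of its merged row by the two weights $c_1\xi,c_2\xi$, and return the result. We may therefore assume that every subcall returns a $y$.

Let $P=R-6(k-1)\kappa M$, with rows $P_a$. The answer for $c$ satisfies

$$P_ay\le0\quad(a>2),\qquad c_1P_1y+c_2P_2y\le0 .$$

So at least one of $P_1y$ and $P_2y$ is nonpositive. At the first pair of the list $P_1y\le0$, and at the last $P_2y\le0$. Bisection finds adjacent pairs whose answers $y,y'$ satisfy $P_1y\le0$ and $P_2y'\le0$.

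At least one of these two pairs has both entries positive. Call it $\bar c$. By (3), either pair differs from $\bar c$ in coordinate $a$ by at most $\kappa\bar c_a+\gamma$. Also $|P|\le2M$. Thus, for $z\in\{y,y'\}$,

$$\bar c_1P_1z+\bar c_2P_2z\ \le\ 2\kappa(\bar c_1M_1+\bar c_2M_2)z+2\gamma m\|z\|_1\ \le\ 4\kappa(\bar c_1M_1+\bar c_2M_2)z .$$

The second inequality uses $\gamma m\le\kappa\tau$ and $M\ge\tau$. Setting $P'=P-4\kappa M$, we obtain $\bar c_1P_1'z+\bar c_2P_2'z\le0$ for both vectors.

If $P_1'y'\le0$, let $\hat y=y'$. Otherwise let

$$\hat y=(P_1'y')\,y-(P_1'y)\,y' .$$

In the second case $\hat y$ is a nonzero nonnegative combination of $y$ and $y'$ with $P_1'\hat y=0$. Since $\bar c_2>0$, this gives $P_2'\hat y\le0$. In both cases, $P'\hat y\le0$.

Round each entry of $\hat y$ to a float with relative error at most $\kappa$, obtaining $\tilde y$. Then

$$(R-6k\kappa M)\tilde y\le(R-6k\kappa M)\hat y+2\kappa M\hat y=P'\hat y\le0 .$$

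It remains to bound the lengths. Every entry of a subinstance is a sum of at most $m$ original entries, each multiplied by at most $m$ ladder points. Every entry of an answer $x$ is a product of at most $k$ ladder points.

The entries of an answer $y$ have mantissas of length $O(\log(1/\kappa))$. Their exponents have magnitude at most $E_k$, where $E_k=2E_{k-1}+E'$ and $E'$ is an integer of polynomial length depending only on the top-level input. So $E_k$ has polynomial length. We include these bounds in the definition of a valid answer. ∎

### A.7 Proposition 5.3

**The list.** For consecutive elements $c<c'$ of $T$, let $j$ be the largest index with $2g_j\le c'-c$. It can be found by binary search. List the points

$$c+g_0,\ \dots,\ c+g_j,\quad c'-g_j,\ \dots,\ c'-g_0 .$$

The points $c+g_l$ and $c'-g_l$ are at distance $g_l$ from $T$. By (3), every step within either half satisfies $z^{(i+1)}\le\psi(z^{(i)})$. The middle step does too, because

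$$c'-c-2g_j<2(g_{j+1}-g_j)\le2\kappa g_j+2\gamma .$$

Concatenate these lists over all consecutive pairs. The total length is at most exponential, and each entry is computable from its index in polynomial time.

**Rising and falling indices.** If $i$ is rising, then $\beta^i$ is a $0$-subsolution at state $k$. For a tested index, the matrix answer is the witness. For $i=0$, we have $\beta^0(k)=0$, so the drift is nonnegative and any action is a witness.

If $i$ is falling, then $\alpha^i$ is a $6m\kappa$-supersolution at $k$. For a tested index, the matrix answer shows this for $\beta^i$. Proposition 3.6 transfers it to $\alpha^i$, because $\alpha^i\le\beta^i$ and both equal $z^{(i)}$ at $k$. For $i=I$, we have $\alpha^I(k)=1$, so the drift is nonpositive.

At the indices found in step 4, it follows that:

- $\beta^i$ is a $\delta_{k-1}$-subsolution at $1,\dots,k$;
- $\alpha^{i+1}$ is a $\delta_{k-1}$-supersolution at $1,\dots,k$;
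- $\alpha^i$ is a $\delta_{k-1}$-supersolution at $1,\dots,k-1$.

**The effect of $\Psi$.** Let $V$ be $\alpha^i$ or $\beta^i$. For every state or terminal $t$,

$$(\Psi V)(t)=V(t)+2\kappa\operatorname{dist}(V(t),T)+e_t\qquad\text{for some }e_t\in[0,2\gamma].$$

For $t\in\{1,\dots,k\}$, this holds because $z+2\kappa\operatorname{dist}(z,T)\le1$ on $[0,1]$. For all other $t$, we have $V(t)\in T$ and can take $e_t=0$.

Distance to $T$ is 1-Lipschitz, and $\gamma\le\kappa\tau$. So Proposition 3.5 applies with $\eta=2\kappa$. Hence $\beta=\Psi\beta^i$ is a $\delta_k$-subsolution at $1,\dots,k$, and $\Psi\alpha^i$ is a $\delta_k$-supersolution at $1,\dots,k-1$.

**The minimum.** At a state $s<k$, both $\alpha^{i+1}$ and $\Psi\alpha^i$ are $\delta_k$-supersolutions. Take the witness of whichever is smaller at $s$. By Proposition 3.6, it is also a witness for their minimum $\alpha$. At state $k$,

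$$\alpha^{i+1}(k)=z^{(i+1)}\le\psi(z^{(i)})=(\Psi\alpha^i)(k),$$

so the witness for $\alpha^{i+1}$ works there.

Since $\psi$ is nondecreasing, $\alpha\le\Psi\alpha^i\le\Psi\beta^i=\beta$. Both potentials take the prescribed values and lie in $[0,1]$. The answer is therefore valid.

**Lengths.** Each prescribed value is $0$, $1$ or an earlier prescribed value, plus or minus one ladder point. It thus has at most $n+1$ terms.

The number $\psi(z)$ is either $1$ or has the form $(1\pm2\kappa)z\mp2\kappa c+2\gamma$ with $c\in T$. Multiplying a float by $1\pm2\kappa$ gives a single float. So applying $\psi$ adds at most $n+2$ terms. It also increases the bounds on mantissa length and exponent magnitude by $O(\log(1/\kappa))$. Taking a minimum selects one of two existing numbers, and witnesses are only copied.

Over $n$ levels, all lengths stay polynomial. We include these level-dependent bounds in the definition of a valid answer. Finally, bisection makes $O(\log I)$ subcalls. ∎

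### A.8 Theorem 5.4

The argument follows [20]. By Propositions 5.1 and 5.3, we have a recursion with a polynomial bound $D$ on the number of simultaneously open calls. Each call is deterministic given the answers to its subcalls. It returns a valid answer whenever those answers are valid, and validity can be checked in polynomial time. Choose a polynomially bounded integer $B$ such that each call makes at most $B-2$ subcalls.

A *configuration* is either a valid answer to the top-level call or a stack of frames. Each frame records a call and the valid answers it has received so far. The first frame is the top-level call, and each later frame is the pending subcall of the one before it. Configurations have polynomial length, and they can be recognized by replaying each frame.

If frame $i$ has received $a_i$ answers, give the stack the score

$$\sum_i(1+a_i)B^{D-i}.$$

Give a valid top-level answer the score $B^D$.

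The neighbor of a stack is found by running its last frame. If that frame needs a further answer, push the corresponding subcall. If it finishes, pop it and pass its answer to its parent, or output the answer if it has no parent. Each of these operations strictly increases the score, since $1+a_i<B$.

Give strings that are not configurations score 0, and make the initial stack their neighbor. The only local maxima are then the valid top-level answers, which are $\delta$-certificates. ∎

### A.9 Corollary 6.1 and Theorem 1.1

Apply Proposition 2.2 with accuracy $\varepsilon/4$, and let $\delta$ be the largest power of two that is at most $\varepsilon/(36n)$. By Proposition 3.4, every $\delta$-certificate of $\Gamma$ satisfies

$$\|(3\hat u-1)-v\|_\infty\le9n\delta+\varepsilon/4\le\varepsilon/2 .$$

We can compute $3\hat u-1$ to within $\varepsilon/4$ in polynomial time. By Theorems 4.1 and 5.4, CERTIFICATE is in PPAD ∩ PLS. This proves part 1. Theorem 1.1 follows from the three descriptions of the limit value in Section 2.

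For part 2, guess a certificate, verify it, and compare the resulting estimate with $c$. A certificate always exists, and under the promise every certificate gives the correct answer. The same witnesses therefore serve for both outcomes.

For part 3, the strategy $x$ guarantees $u-6n\delta$ in $\Gamma$. By Proposition 2.2, in the discounted game it guarantees

$$v_\mu-18n\delta\ge v-\varepsilon .$$

Against any strategy of P2, the discounted payoff is at most the probability of reaching the target. So $x$ is $\varepsilon$-optimal in the reachability game. Both constructions produce witnesses whose entries are floats. ∎
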